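\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
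\newcommand{\hOm}{\widehat{\Omega}}
\newcommand{\As}{\mathcal{A}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ks}{\mathcal{K}}
\newcommand{\Ns}{\mathcal{N}}
\newcommand{\ga}{\mathfrak{g}}
\newcommand{\ma}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\tp}{\langle p^{\infty}\rangle}

\title[A Torelli theorem for Hodge--Tate structures]{A Torelli theorem for Hodge--Tate structures and algebraic cycles in $p$-adic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a complete algebraically closed extension of $\Q_p$. We prove that every smooth projective variety over $C$, suitably embedded in projective space, is determined by the Hodge--Tate filtrations on the middle cohomology of its Kummer covers of $p$-power degree. For a general embedding of large codimension, the analytic $p$-divisible groups of these covers already suffice. A parallel result for subvarieties of abelian varieties shows that certain isomorphisms of analytic $p$-divisible groups are algebraic. No Galois action is involved. We deduce these theorems from a Hodge--Tate form of the generalized Hodge conjecture, which we prove, up to torsion, for Iwasawa cohomology classes of middle degree in semismall abelian towers.
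\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a complete algebraically closed extension $C$ of $\Q_p$. Scholze and Weinstein \cite[Thm.~B]{SW13} classified $p$-divisible groups over $\Os_C$ by their Hodge--Tate filtrations, in analogy with Riemann's description of complex tori. Fargues \cite{Far19} gave such a classification for analytic $p$-divisible groups. Gerth \cite{Ger26} extended it to families, and deduced that the Hodge--Tate period of an abelian variety $A$ records exactly the subgroup $A\tp$ of topologically $p$-torsion points.

This is much less than what a complex period records. All ordinary elliptic curves with good reduction over $C$ have the same group $E\tp\cong\Q_p/\Z_p\times\G_m\tp$, so the Torelli theorem fails. Taking two such curves that are not isogenous, one finds a class in $H^2(E\times E',\Z_p)$ which lies in the middle step of the Hodge--Tate filtration but not in the span of the algebraic classes. So the Hodge conjecture fails too. One may then wonder whether Hodge--Tate structures over $C$ can determine varieties, or produce algebraic cycles, at all.

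We show that they do both once a variety is replaced by a $p$-adic tower of covers. The Torelli statements are Theorems \ref{intro: projective} and \ref{intro: abelian}, the first of which applies to every smooth projective variety. The statement on cycles is Theorem \ref{intro: cycles}.

\subsection{Torelli theorems}
For a smooth projective variety $Z$ over $C$, the space $H^k(Z,\Z_p)\otimes C$ has a decreasing Hodge--Tate filtration with $\Fil^i/\Fil^{i+1}=H^i(Z,\Omega^{k-i})$. Its smallest step has a geometric meaning. By \cite[\S4.2]{Ger26}, the $k$th higher direct image of $\G_m\tp$ contains a maximal analytic $p$-divisible group $\Hs^k(Z)$, which is classified by the lattice $H^k(Z,\Z_p)/\mathrm{torsion}$ and the subspace $\Fil^k=H^k(Z,\Os)$.

Let $X\subseteq\Pro^g$ be smooth and connected of dimension $d\geq1$. We call $X$ \emph{admissible} if $2d\leq g$ and $X$ is transversal to all intersections of coordinate hyperplanes. By Bertini's theorem, every smooth connected projective variety of positive dimension has an admissible embedding. Let $X_m$ be the preimage of $X$ under $[x_0:\dots:x_g]\mapsto[x_0^{p^m}:\dots:x_g^{p^m}]$. It is smooth, and $\Gamma=T_p\G_m^g$ acts on it. We put
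\[ L(X_m)=H^d(X_m,\Z_p)/\mathrm{torsion}. \]
If $Y$ is a second admissible subvariety of dimension $d$, an \emph{isomorphism} $\Phi\colon L(Y_\bullet)\to L(X_\bullet)$ is a family of $\Gamma$-equivariant isomorphisms $\Phi_m\colon L(Y_m)\to L(X_m)$ that commute with pushforward from level $m+1$ to level $m$.

\begin{thm}[Theorem \ref{thm: torelli}]\label{intro: projective}
Let $X,Y\subseteq\Pro^g$ be admissible of dimension $d$. The following are equivalent.
\begin{enumerate}
\item There is $t\in\G_m^g(C)$ with $X=tY$.
\item There is an isomorphism $L(Y_\bullet)\to L(X_\bullet)$ that respects the Hodge--Tate filtrations.
\end{enumerate}
If $g\geq 6d$ and the coordinates are general with respect to $Y$, they are also equivalent to:
\begin{enumerate}
\item[(3)] There is an isomorphism $L(Y_\bullet)\to L(X_\bullet)$ that is induced by isomorphisms of analytic $p$-divisible groups $\Hs^d(Y_m)\cong\Hs^d(X_m)$.
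\end{enumerate}
\end{thm}

We call a smooth connected subvariety $X$ of an abelian variety $A$ \emph{admissible} if $1\leq\dim X\leq\frac12\dim A$ and its normal bundle is ample. We then put $X_m=[p^m]^{-1}(X)$ and $\Gamma=T_pA$. Here the ambient variety has to be recovered as well.

\begin{thm}[Theorem \ref{thm: torelli}]\label{intro: abelian}
Let $X\subseteq A$ and $Y\subseteq B$ be admissible of the same dimension. Let $\alpha\colon A\tp\to B\tp$ be an isomorphism, and use it to identify $T_pA$ with $T_pB$. Suppose that some isomorphism $L(Y_\bullet)\to L(X_\bullet)$ respects the Hodge--Tate filtrations. Then there are an integer $N$ prime to $p$ and an isogeny $\psi\colon A\to B$ inducing $N\alpha$, such that $\psi(X)$ is a translate of $[N](Y)$. If neither $X$ nor $Y$ is stable under a non-zero translation, then $X\cong Y$.
\end{thm}

Suppose that the varieties are defined over a complete discretely valued field $K$ with perfect residue field, and that $C$ is its completed algebraic closure. By Tate's theorem on the cohomology of $C(i)$ \cite{Tat67}, Galois-equivariant maps preserve Hodge--Tate filtrations. We thus obtain the following.

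\begin{cor}\label{intro: galois}
In this situation, the conclusions of Theorems \ref{intro: projective}(1) and \ref{intro: abelian} hold over $C$ whenever there is a Galois-equivariant isomorphism $L(Y_\bullet)\to L(X_\bullet)$, taken in the abelian case relative to a Galois-equivariant isomorphism $T_pA\cong T_pB$.
\end{cor}

For a curve in its Jacobian, these data can be read off from the arithmetic fundamental group. The closest earlier result is therefore Mochizuki's anabelian theorem \cite{Moc99}, where $p$-adic Hodge theory was used to reconstruct a curve. Schmidt and Stix \cite{SS16} deduced from it results for subvarieties of products of hyperbolic curves over finitely generated fields. These theorems need a Galois action, and they concern varieties built from curves. Over the complex numbers, there are Hodge-theoretic reconstruction theorems of Topaz \cite{Top17} for function fields and of Wang \cite{Wan26} for hyperbolic curves. Terasoma \cite{Ter97} used the Hodge theory of Kummer twists to study hypergeometric sheaves.

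\subsection{Algebraic cycles in towers}
Let $W$ be a smooth connected projective variety of dimension $n$. Let $\Gamma\cong\Z_p^h$, let $(W_m)_m$ be a $\Gamma$-torsor over $W$, and put
\[ \Lambda=\Z_p[[\Gamma]],\qquad H^i(W,\Lambda)=\varprojlim_m H^i(W_m,\Z_p), \]
the limit being taken along trace maps. The torsor gives $h$ classes in $H^1(W,\Z_p)$, and hence $h$ differential forms on $W$. For a smooth irreducible locally closed $S\subseteq W$, let $\rk(S)$ be the generic rank of the subsheaf of $\Omega^1_S$ that these forms span. We call the tower \emph{semismall} if
\[ \rk(S)\geq n-2\codim S\quad\text{for all }S. \]
For the full Albanese tower, this says that the Albanese map is semismall in the usual sense, see \cite{dCM02}. In general the forms only define a foliation, whose leaves need not be algebraic.

\begin{thm}[Theorem \ref{thm: cycles}]\label{intro: cycles}
Assume that the tower is semismall. Let $\gamma=(\gamma_m)\in H^n(W,\Lambda)$ be such that $\gamma_m\in\Fil^c$ for all $m$.
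\begin{enumerate}
\item There is a non-zero $f\in\Lambda$ such that $f\gamma$ vanishes outside a Zariski closed subset of codimension at least $c$.
\item If $n=2c$, then $f\gamma$ is a $\Lambda$-linear combination of classes of subvarieties of codimension $c$ over whose smooth loci the tower is trivial.
\end{enumerate}
\end{thm}

This is the analogue of Grothendieck's generalized Hodge conjecture \cite{Gro69}. In the body of the paper $W$ may be open. The Torelli theorems follow by taking for $W$ the product of the two varieties, or of their parts in the torus, with the difference of the two towers. The isomorphism $\Phi$ defines a class $\gamma$, and the resulting cycle is the correspondence that we are looking for.

The $p$-adic input is Theorem \ref{thm: injectivity}. It says that for a tower of rank $r$, after shrinking the base, Iwasawa cohomology starts in degree $r$, and that a class of degree $r$ is determined by the holomorphic $r$-forms attached to it at the finite levels. The vanishing part follows the method of Scholze \cite[\S4.2]{Sch15}, see also \cite{Rei19}. That this method needs only perfectoid residue fields is due to He \cite{He24}. The perfectoidness criteria of \cite{He24} and \cite{BCH25} do not cover our towers, so we give a direct argument. Theorem \ref{intro: cycles} is then proved one codimension at a time, using Deligne's description of classes with support. Our use of generic characters is modelled on the Mellin transform of \cite{GL96} and \cite{BSS18}.

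\subsection{Limitations and generalizations}
Theorem \ref{intro: cycles} concerns trace-compatible families of classes, and it says nothing about $\Lambda$-torsion classes. It does not prove the classical Hodge or Tate conjecture. Some hypothesis on the tower is necessary, since the example of $E\times E'$ shows that the statement is false for $\Gamma=0$. Semismallness is the only reason for the bound on $\dim X$ in Theorem \ref{intro: abelian}, and we do not know whether that theorem holds for hypersurfaces of dimension at least two. Nor do we know whether finitely many levels suffice in Theorem \ref{intro: projective}.

\subsection{Plan of the paper}
Section \ref{sec: prelim} collects facts on Hodge--Tate filtrations and Iwasawa cohomology. Section \ref{sec: forms} contains the perfectoid arguments. We construct algebraic cycles in Section \ref{sec: cycles} and deduce the Torelli theorems in Section \ref{sec: torelli}.

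\subsection*{Notations}
\begin{itemize}
\item We fix an isomorphism $\Z_p(1)\cong\Z_p$ and omit Tate twists. We write $H^k(Z)_C=H^k(Z,\Z_p)\otimes C$. Almost mathematics refers to the maximal ideal $\ma$ of $\Os_C$.
\item Varieties are reduced and quasi-projective over $C$. Smooth varieties are equidimensional but may be disconnected. The adic space attached to $Z$ is $Z^{\an}$.
\item The varieties and covers in any given argument are defined over a countable algebraically closed field. Embedding that field in $\mathbb{C}$, we may apply results of topology and complex Hodge theory to their \'etale and coherent cohomology.
\end{itemize}

\section{Preliminaries}\label{sec: prelim}

\subsection{The Hodge--Tate filtration}
Let $Z$ be a smooth rigid space over $C$, and let $\nu$ be the projection from its pro-\'etale site to its \'etale site. The functorial isomorphisms $R^k\nu_*\hO\cong\Omega_Z^k$ of \cite[Prop.~3.23]{Sch13b} give maps
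\[ \HT\colon H^k(Z,\Z_p)\to H^0(Z,\Omega^k_Z). \]
The Kummer class $\kappa(u)$ of a unit $u$ satisfies $\HT(\kappa(u))=\dlog u$ \cite[Lemma 3.24]{Sch13b}. For a smooth variety, we write $\HT$ for the resulting map to analytic forms and for its $C$-linear extension.

If $Z$ is a smooth projective variety, then $H^k(Z)_C=H^k(Z^{\an},\hO)$ by \cite[Thm.~5.1]{Sch13a}, and the Leray spectral sequence of $\nu$ degenerates \cite[Thm.~13.3]{BMS18}. It defines the Hodge--Tate filtration, and $\Fil^1$ is the kernel of $\HT$.

\begin{lemma}\label{lemma: strictness}
Let $Z$ be smooth and projective of dimension $n$.
\begin{enumerate}
\item Pullbacks and cup products respect the Hodge--Tate filtration. Under Poincar\'e duality, the orthogonal of $\Fil^iH^k(Z)_C$ is $\Fil^{n-i+1}H^{2n-k}(Z)_C$.
\item Let $T_a\to Z$ be finitely many morphisms from smooth projective varieties of dimensions $n-j_a$. Then the Gysin map
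\[ \bigoplus_a H^{n-2j_a}(T_a)_C\to H^n(Z)_C \]
sends $\bigoplus_a\Fil^{c-j_a}$ onto the intersection of its image with $\Fil^c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The filtration is induced by the canonical filtration of the algebra $R\nu_*\hO$, so it is functorial and multiplicative. As $\Fil^{n+1}H^{2n}(Z)_C=0$, the two spaces in (1) are orthogonal. Their dimensions are complementary by Serre duality.

The transpose of the map in (2) is the pullback $H^n(Z)_C\to\bigoplus_aH^n(T_a)_C$. Its associated graded is the pullback on Hodge cohomology, which has the same rank by the complex Hodge decomposition. A filtered map with the same rank as its associated graded is strict. Hence its transpose is strict for the dual filtrations, and these are computed by (1).
\end{proof}

\begin{definition}
For a smooth variety $U$ of dimension $n$, let $F^c(U)\subseteq H^n(U)_C$ be the set of classes that extend to a class in $\Fil^cH^n(\overline U)_C$ for some smooth projective compactification $\overline U$.
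\end{definition}

Two such compactifications are dominated by a third. Hence $F^c(U)$ is a subspace, stable under the automorphisms of $U$. By Lemma \ref{lemma: strictness}(2), the trace along a finite \'etale cover $U'\to U$ maps $F^c(U')$ to $F^c(U)$. If $U$ is projective, then $F^c(U)=\Fil^c$.

\subsection{Towers and Iwasawa cohomology}
Let $\Gamma$ be a finite free $\Z_p$-module. The ring $\Lambda=\Z_p[[\Gamma]]$ is a noetherian domain.

\begin{definition}
Let $W$ be a smooth variety and let $G$ be the product of an abelian variety and a torus. Pull back the $T_pG$-torsor $\varprojlim_{[p]}G\to G$ along a morphism $W\to G$, and push it out along a linear map $T_pG\to\Gamma$. A $\Gamma$-torsor obtained in this way is called a \emph{tower} on $W$. We write $W_m\to W$ for the associated $\Gamma/p^m\Gamma$-torsor.
\end{definition}

If $W$ is connected and projective, the Albanese map shows that every $\Gamma$-torsor is a tower. Each $\lambda\in\Hom(\Gamma,\Z_p)$ gives a class $c_\lambda\in H^1(W,\Z_p)$ and a form $\omega_\lambda=\HT(c_\lambda)$. This form is the pullback of an invariant form on $G$, so it is algebraic. Towers restrict to subvarieties. We define $\rk(S)$, semismallness and $H^i(W,\Lambda)$ as in the introduction, using the forms $\omega_\lambda$. As the groups $H^i(W_m,\Z_p)$ are compact, Gysin sequences remain exact in the limit.

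By a \emph{character} we mean a character $\chi\colon\Gamma\to C^\times$ of finite order. It extends to a ring homomorphism $\Lambda\to C$, and no non-zero element of $\Lambda$ is killed by all characters. We have
\[ H^i(W_m)_C=\bigoplus_{\chi^{p^m}=1}H^i(W,\chi), \]
where $H^i(W,\chi)$ is the cohomology of a local system of rank one, on which $\Lambda$ acts through $\chi$.

\begin{lemma}\label{lemma: generic}
There is a non-zero $f\in\Lambda$ such that, for all $i$, the module $H^i(W,\Lambda)[1/f]$ is finite free and the map $H^i(W,\Lambda)\otimes_{\Lambda,\chi}C\to H^i(W,\chi)$ is bijective whenever $\chi(f)\neq0$. The same holds with compact supports.
\end{lemma}
\begin{proof}
A complex variety has the homotopy type of a finite CW complex, and it is the complement of a subcomplex in a finite simplicial complex. So there is a bounded complex of finite free $\Lambda$-modules that computes $H^*(W,\Lambda)$ and whose base change along $\chi$ computes $H^*(W,\chi)$, and similarly with compact supports. Invert an element $f$ that makes its cohomology modules free. The complex then splits.
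\end{proof}

In particular, $H^i(W,\Lambda)$ is the cohomology of a local system of free $\Lambda$-modules of rank one, again denoted $\Lambda$. Its dual $\Lambda^\vee$ belongs to the opposite tower. Poincar\'e duality and the K\"unneth formula hold for these local systems at the level of complexes.

\section{Iwasawa classes and differential forms}\label{sec: forms}

This section is devoted to the following statement.

\begin{thm}\label{thm: injectivity}
Let $S$ be a smooth irreducible variety with a tower, and let $r=\rk(S)$. After replacing $S$ by a dense open subset, we have:
\begin{enumerate}
\item $H^i(S,\Lambda)=0$ for $i<r$;
\item if $\gamma\in H^r(S,\Lambda)$ satisfies $\HT(\gamma_m)=0$ for all $m$, then $\gamma=0$.
\end{enumerate}
\end{thm}

We call $S$ \emph{good} if (1) and (2) hold without shrinking.

\subsection{Perfectoid residue fields}
Let $F$ be a valued extension of $C$ of rank one. The module $\Omega_F^+=\Omega^1_{\Os_F/\Os_C}$ is torsion-free by \cite[Thm.~6.5.20]{GR03}. Let $\hOm_F^+$ be its $p$-adic completion, and let $\hOm_F=\hOm_F^+[1/p]$. The derivation $d\colon F\to\hOm_F$ is continuous. Thus, if $F$ is complete, analytic $1$-forms can be pulled back to $\hOm_F$ along $F$-points.

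Any $u\in F^\times$ can be scaled by a power of $p$ so that $|p|\leq|u|\leq1$. Therefore $\dlog(F^\times)\subseteq p^{-1}\hOm_F^+$, and $\dlog$ extends to a map
\[ \dlog\colon H^1(F,\Z_p)=\varprojlim_mF^\times/F^{\times p^m}\to p^{-1}\hOm_F^+, \]
functorial in $F$. The next lemma is a variant of Coleman's description of the Hodge--Tate map \cite{Col84}.

\begin{lemma}\label{lemma: dlog}
Let $G$ be the product of an abelian variety and a torus, and let $c\in H^1(G,\Z_p)$. If $F$ is complete and $x\in G(F)$, then $x^*\HT(c)=\dlog(x^*c)$ in $\hOm_F$.
\end{lemma}
\begin{proof}
The class $c$ is given by a homomorphism $T_pG\to\Z_p$, and $\HT(c)$ is an invariant form. So both sides are additive in $x$. On a torus, $c$ is a $\Z_p$-linear combination of Kummer classes of characters, and the formula is clear. We may thus assume that $G$ is an abelian variety.

Raynaud's uniformization \cite[Thm.~7.6.4]{Lut16} provides a split torus $T$, an extension $\mathfrak E$ of a formal abelian scheme by a split formal torus over $\Os_C$, and homomorphisms $T^{\an}\to G^{\an}$ and $\mathfrak E_\eta\to G^{\an}$. The images of $T(F)$ and $\mathfrak E(\Os_F)$ generate $G(F)$. Points of $T$ are treated as before, so let $x\in\mathfrak E(\Os_F)$.

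Fix $m$. On $\mathfrak E_\eta$, the torsor $c\bmod p^m$ is the pushout of $[p^m]$ along a homomorphism $\mathfrak E[p^m]_\eta\to\mu_{p^m}$. This homomorphism extends over $\Os_C$, because the Cartier dual of $\mathfrak E[p^m]$ is finite. So the torsor extends to a $\mu_{p^m}$-torsor on $\mathfrak E$. Choose an affine open $\mathfrak U=\Spf(R)$ containing $x$, \'etale over a formal torus, on which it is the Kummer torsor of some $u\in R^\times$. Then
\[ c|_{\mathfrak U_\eta}=\kappa(u)+p^mc',\qquad c'\in H^1(\mathfrak U_\eta,\Z_p). \]
Modulo torsion, $H^1(\mathfrak U_\eta,\hO^+)$ is almost generated over $R$ by the Kummer classes of the toric coordinates, see \cite[Lemma 5.5]{Sch13a} and \cite[\S8]{BMS18}. Hence $\HT(c')\in p^{-1}\Omega^1_{\mathfrak U}(\mathfrak U)$, and
\[ x^*\HT(c)-\dlog(x^*c)=p^m\big(x^*\HT(c')-\dlog(x^*c')\big)\in p^{m-1}\hOm_F^+. \]
As $m$ is arbitrary, the difference vanishes.
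\end{proof}

\begin{lemma}\label{lemma: perfectoid}
Let $S$ be a smooth variety with a tower whose forms $\omega_\lambda$ generate $\Omega_S^1$. Let $x\in S^{\an}$ have completed residue field $F$. Let $F_\infty/F$ be the algebraic extension cut out by the fibre of the tower at $x$. Then the completion of $F_\infty$ is perfectoid.
\end{lemma}
\begin{proof}
The classes $x^*c_\lambda$ vanish over $F_\infty$. By Lemma \ref{lemma: dlog}, the forms $x^*\omega_\lambda$ map to zero in $\hOm_{F_\infty}$. Since the $\omega_\lambda$ generate $\Omega^1_S$, the derivation $d\colon F_\infty\to\hOm_{F_\infty}$ kills the values of all analytic functions defined near $x$. It then kills $F$ by continuity, and $F_\infty$ because $F_\infty/F$ is separable algebraic. As $\hOm^+_{F_\infty}$ is torsion-free, the map $\Omega^+_{F_\infty}\to\hOm^+_{F_\infty}$ is zero. In other words, $\Omega^+_{F_\infty}$ is $p$-divisible.

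Let $\overline F$ be an algebraic closure of $F_\infty$. The map $\Os_{\overline F}\otimes\Omega^+_{F_\infty}\to\Omega^+_{\overline F}$ has $p$-divisible image, torsion cokernel and torsion-free target. It is therefore surjective, that is, $\Omega^1_{\Os_{\overline F}/\Os_{F_\infty}}=0$. So $F_\infty$ is deeply ramified. By \cite[Prop.~6.6.6]{GR03}, Frobenius is surjective on $\Os_{F_\infty}/p$.
\end{proof}

\subsection{Towers of maximal rank}

\begin{proposition}\label{prop: full rank}
Let $S$ be a smooth variety of dimension $r$ with a tower whose forms generate $\Omega_S^1$. Then statements (1) and (2) of Theorem \ref{thm: injectivity} hold for $S$.
\end{proposition}
\begin{proof}
\emph{Step 1: comparison with the analytic topology.} Choose a projective compactification $\overline S$, and let $j\colon|S^{\an}|\to|\overline S{}^{\an}|$ be the inclusion. For a complex $\Ks$ of sheaves on $|S^{\an}|$, put
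\[ H^i_!(\Ks)=H^i(|\overline S{}^{\an}|,j_!\Ks). \]
The space $|\overline S{}^{\an}|$ is spectral of dimension $r$. On sheaves, $H^i_!$ therefore commutes with filtered colimits and vanishes for $i>r$ \cite{Sche92}. In particular, $H^r_!$ is right exact.

Let $\As_m$ be the direct image on $|S^{\an}|$ of the sheaf $\Os^+$ of $S_m^{\an}$. Let $\Ks_{m,N}$ be the derived direct image on $|S^{\an}|$ of the \'etale sheaf $\Os^+/p^N$ of $S_m^{\an}$. For a constructible $\mathbb F_p$-sheaf $\mathcal F$ on a proper variety, the cohomology of $\mathcal F\otimes\Os^+/p$ is almost isomorphic to $H^*(\mathcal F)\otimes\Os_C/p$ \cite[Thm.~3.13]{Sch13b}. By d\'evissage, this gives almost isomorphisms
\begin{equation}\label{eq: primitive}
H^i_c(S_m,\Z/p^N)\otimes\Os_C\to H^i_!(\Ks_{m,N}),
\end{equation}
compatible with pullbacks and cup products. Here we use that the stalk at $x$ of a derived direct image from the \'etale site is the \'etale cohomology of $\Spa(F,F^+)$, where $(F,F^+)$ is the completed residue field at $x$ \cite[\S\S2.4, 2.6]{Hub96}. In particular, this direct image commutes with $j_!$.

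The pullback of the tower to $\Spa(F,F^+)$ is an affinoid perfectoid space $P_x$. Indeed, its ring of functions is that of continuous maps from a profinite set to $\widehat F_\infty$, and Lemma \ref{lemma: perfectoid} applies. The stalk of $\varinjlim_m\Ks_{m,N}$ at $x$ is the \'etale cohomology of $\Os^+/p^N$ on $P_x$. By \cite[Prop.~7.13]{Sch12}, this is almost $\Os^+(P_x)/p^N$, placed in degree $0$. Hence
\begin{equation}\label{eq: acyclic}
\varinjlim_m\As_m/p^N\to\varinjlim_m\Ks_{m,N}
\end{equation}
is an almost quasi-isomorphism.

\emph{Step 2: vanishing.} By \eqref{eq: primitive} and \eqref{eq: acyclic}, we have $\varinjlim_mH^i_c(S_m,\Z/p^N)=0$ for $i>r$. Statement (1) follows by Poincar\'e duality.

\emph{Step 3: injectivity.} Let $\gamma$ be as in (2), and let $\xi\in H^r_c(S_m,\Z/p^N)$. By duality, it suffices to prove that $\langle\xi,\gamma_m\rangle=0$. Since $\gamma$ is trace-compatible, this pairing does not change when $\xi$ is pulled back to a higher level.

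Fix $\varepsilon\in\ma$. We use \eqref{eq: acyclic} and the right exactness of $H^r_!$. After increasing $m$, the image of $\varepsilon\xi$ in $H^r_!(\Ks_{m,N})$ comes from a class
\[ \eta\in H^r_!(\As_m). \]
Moreover, $\eta$ comes from the extension by zero of $\As_m|_U$ for some quasi-compact open $U\subseteq S^{\an}$. From now on $m$, $\eta$ and $U$ are fixed.

For $M\geq N$, cup product with $\gamma_m$ is a morphism $\As_m\to\Ks_{m,M}[r]$. It gives a class $\eta\cup\gamma_m\in H^{2r}_!(\Ks_{m,M})$. Applying \eqref{eq: primitive} and the trace map, we get an almost element
\[ \ell_M\in\Hom(\ma,\Os_C/p^M). \]
These are compatible as $M$ varies, so they define $\ell\in\Hom(\ma,\Os_C)=\Os_C$. Also $\ell_N$ is given by $\varepsilon\langle\xi,\gamma_m\rangle$. We claim that $\ell$ is torsion.

The complex $\Ks_{m,M}$ is almost concentrated in degrees $\leq r$ \cite[Lemma 5.6]{Sch13a}. Let $\mathcal R_M$ be its cohomology sheaf in degree $r$. Then $H^{2r}_!(\Ks_{m,M})$ is almost isomorphic to $H^r_!(\mathcal R_M)$. Under this identification, $\eta\cup\gamma_m$ is the image of $\eta$ under the map $\As_m\to\mathcal R_M$ given by the section that $\gamma_m$ defines.

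Cover $U$ by finitely many affinoids, and let $V\subseteq S_m^{\an}$ be the preimage of one of them. Since $V$ is affinoid,
\[ H^r(V,\hO^+)[1/p]=H^r(V,\hO)=\Omega^r(V). \]
As $\HT(\gamma_m)=0$, a single power $p^a$ kills the image of $\gamma_m$ in $H^r(V,\hO^+)$ for all these $V$. Thus $p^a$ kills the map $\As_m|_U\to\mathcal R_M|_U$ for every $M$. It follows that $p^a\ell_M=0$ for every $M$, which proves the claim.

Hence $\ell=0$, and $\varepsilon\langle\xi,\gamma_m\rangle$ is almost zero in $\Os_C/p^N$. This holds for every $\varepsilon\in\ma$, so the element $\langle\xi,\gamma_m\rangle$ of $\Z/p^N$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: injectivity}]
Let $k=\dim S-r$. Choose $k$ rational functions whose differentials, together with the $\omega_\lambda$, generate $\Omega^1_S$ generically. After shrinking $S$, they define a smooth surjection $q\colon S\to B$ onto an open subset of $\mathbb A^k$, and the $\omega_\lambda$ generate $\Omega^1_{S/B}$. By resolution of singularities and generic smoothness, we may shrink $B$ so that $S$ is the complement of a relative normal crossings divisor in a smooth proper $B$-scheme.

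Fix $b\in B(C)$, and let $\Lambda'$ run through the rings $\Z/p^N[\Gamma/p^m\Gamma]$. Since we are in characteristic zero, the sheaves $R^iq_*\Lambda'$ are locally constant with stalk $H^i(S_b,\Lambda')$ \cite[Th.~finitude, Appendice]{Del77}. For $i<r$, these finite groups have inverse limit zero, by Proposition \ref{prop: full rank} applied to $S_b$. They thus form a pro-zero system, and so do the sheaves, because $B$ is connected. The Leray spectral sequence gives (1), and shows that the restriction $H^r(S,\Lambda)\to H^r(S_b,\Lambda)$ is injective. Since $\HT$ commutes with restriction, (2) follows from Proposition \ref{prop: full rank}.
\end{proof}

\section{Algebraic cycles}\label{sec: cycles}

In this section, $W$ is a smooth connected variety of dimension $n$ with a semismall tower. A class in $H^n(W,\Lambda)$ is \emph{supported in codimension $c$} if it vanishes on the complement of a closed subset of codimension at least $c$.

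Let $\Sigma\subseteq W$ be closed and irreducible of codimension $c$, and suppose that the tower is trivial on its smooth locus. A trivialization lifts $\Sigma$ to compatible cycles on the $W_m$. Their classes form an element $[\Sigma]\in H^{2c}(W,\Lambda)$, well defined up to the action of $\Gamma$.

\begin{thm}\label{thm: cycles}
Let $\gamma\in H^n(W,\Lambda)$ satisfy $\gamma_m\in F^c(W_m)$ for all $m$.
\begin{enumerate}
\item There is a non-zero $f\in\Lambda$ such that $f\gamma$ is supported in codimension $c$.
\item If $n=2c$, then $f\gamma$ is a $\Lambda$-linear combination of classes $[\Sigma]$ as above.
\end{enumerate}
\end{thm}

We need two lemmas and an inductive step.

\begin{lemma}\label{lemma: perverse}
For every open $U\subseteq W$ and every $i<n$, we have $H^i(U,\Lambda)=0$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm: injectivity} and noetherian induction, there is a chain of open subsets $\emptyset=U_0\subseteq\dots\subseteq U_s=U$ such that each $S=U_k\setminus U_{k-1}$ is smooth, irreducible and good. With $j=\codim S$, we have the Gysin sequence
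\[ H^{i-2j}(S,\Lambda)\to H^i(U_k,\Lambda)\to H^i(U_{k-1},\Lambda). \]
The first term vanishes, since $i-2j<n-2j\leq\rk(S)$. We conclude by induction on $k$.
\end{proof}

\begin{lemma}\label{lemma: middle}
If $n=2c$, every class in $H^n(W,\Lambda)$ that is supported in codimension $c$ is a $\Lambda$-linear combination of classes $[\Sigma]$.
\end{lemma}
\begin{proof}
The class comes from $H^{2c}_Z(W,\Lambda)$ for a closed subset $Z$ of codimension at least $c$. By purity, this module is $\bigoplus_\Sigma H^0(\Sigma^{\mathrm{sm}},\Lambda)$, where $\Sigma$ runs through the components of $Z$ of codimension $c$. Monodromy acts on the domain $\Lambda$ by multiplication by elements of $\Gamma$. So a summand is zero unless the tower is trivial on $\Sigma^{\mathrm{sm}}$, in which case it has a generator that maps to $[\Sigma]$.
\end{proof}

We call a smooth irreducible locally closed $S\subseteq W$ \emph{relevant} if $\rk(S)=n-2\codim S$.

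\begin{proposition}\label{prop: step}
Let $\gamma\in H^n(W,\Lambda)$ be supported in codimension $j$. Assume one of the following.
\begin{enumerate}
\item No subvariety of codimension $j$ is relevant.
\item We have $\gamma_m\in F^{j+1}(W_m)$ for all $m$.
\end{enumerate}
Then $f\gamma$ is supported in codimension $j+1$ for some non-zero $f\in\Lambda$.
\end{proposition}
\begin{proof}
Let $\gamma$ vanish outside a closed subset $Z$ of codimension at least $j$. Choose a closed $Z'\subseteq Z$, of codimension at least $j+1$ in $W$, such that $S=Z\setminus Z'$ is smooth of pure codimension $j$ with good components. Put $U=W\setminus Z'$, and consider the Gysin sequence
\[ H^{n-1}(U\setminus S,\Lambda)\to H^{n-2j}(S,\Lambda)\xrightarrow{i_*}H^n(U,\Lambda)\to H^n(U\setminus S,\Lambda). \]
We have $\gamma|_U=i_*\beta$ for some $\beta$, and it suffices to show that $\beta$ is torsion. On a component of $S$ that is not relevant, $\beta$ vanishes by Theorem \ref{thm: injectivity}(1). This settles case (1).

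Assume (2). By Lemmas \ref{lemma: perverse} and \ref{lemma: generic}, there is a non-zero $f$ such that $H^{n-1}(U\setminus S,\chi)=0$ whenever $\chi(f)\neq0$. So $f$ kills $H^{n-1}(U_m\setminus S_m)_C$ for every $m$. Consequently, it kills the kernel of
\begin{equation}\label{eq: gysin}
i_*\colon H^{n-2j}(S_m)_C\to H^n(U_m)_C.
\end{equation}

Fix $m$. Extend $\gamma_m$ to a class $\overline\gamma\in\Fil^{j+1}$ on a smooth projective compactification $\overline W_m$. Let $T\subseteq\overline W_m$ be the complement of $W_m\setminus Z_m$. Let $T_a$ be projective resolutions of the irreducible components of $T$, chosen to be isomorphisms over the smooth loci. The class $\overline\gamma$ vanishes outside $T$. By a theorem of Deligne \cite[Cor.~8.2.8]{Del74}, it is therefore a sum of Gysin images of classes
\[ b_a\in H^{n-2j_a}(T_a)_C,\qquad j_a=n-\dim T_a. \]
By Lemma \ref{lemma: strictness}(2), we may choose $b_a\in\Fil^{j+1-j_a}$.

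The components of $T$ that meet $U_m$ are the closures of the components of $S_m$. For these we have $j_a=j$, so $b_a\in\Fil^1$ and $\HT(b_a)=0$. Restricting them gives a class $b\in H^{n-2j}(S_m)_C$ with
\[ \HT(b)=0,\qquad i_*b=\gamma_m|_{U_m}=i_*\beta_m. \]
Thus $\beta_m-b$ lies in the kernel of \eqref{eq: gysin}, and $f\beta_m=fb$. The map $\HT$ commutes with deck transformations, so $\HT(f\beta_m)=0$.

The element $f$ does not depend on $m$. By Theorem \ref{thm: injectivity}(2), the class $f\beta$ vanishes on the relevant components of $S$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: cycles}]
The hypothesis on $\gamma$ is stable under multiplication by $\Lambda$. Applying Proposition \ref{prop: step}(2) for $j=0,\dots,c-1$ gives (1). Then (2) follows from Lemma \ref{lemma: middle}.
\end{proof}

\begin{remark}
If $W$ is projective and $\gamma$ is supported in codimension $c$, then $\gamma_m\in\Fil^c$ for all $m$, by Deligne's theorem and Lemma \ref{lemma: strictness}(2). So the two conditions are equivalent up to multiplication by non-zero elements of $\Lambda$.
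\end{remark}

\section{Torelli theorems}\label{sec: torelli}

We treat the two settings of the introduction together. In the \emph{projective case}, $X$ and $Y$ are admissible subvarieties of $\Pro^g$, we put $G=G'=\G_m^g$, and $\alpha$ is the identity. In the \emph{abelian case}, $X\subseteq G=A$ and $Y\subseteq G'=B$ are admissible, $g=\dim A$, and $\alpha\colon A\tp\to B\tp$ is an isomorphism. In both cases $X$ and $Y$ have dimension $d$. We write $X^\circ=X\cap G$ and $Y^\circ=Y\cap G'$.

By \cite{Far19}, see also \cite[Thm.~1.1 and \S4.3]{Ger26}, giving $\alpha$ amounts to giving identifications
\[ \Gamma=T_pG=T_pG',\qquad\ga=\Lie G=\Lie G' \]
that are compatible with the Hodge--Tate maps. That is, for each $\lambda\in\Hom(\Gamma,\Z_p)$, the invariant forms $\omega_\lambda$ on $G$ and on $G'$ define the same element of $\ga^\vee$. These elements span $\ga^\vee$. By translation, we regard the tangent spaces $T_x$ of $X^\circ$ and $T_y$ of $Y^\circ$ as subspaces of $\ga$. Consider the condition
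\begin{equation}\tag{$*$}\label{eq: general}
T_{y}+T_{y'}+T_{y''}\text{ is a direct sum for any three distinct points }y,y',y''\in Y^\circ.
\end{equation}

\begin{thm}\label{thm: torelli}
Let $\Phi\colon L(Y_\bullet)\to L(X_\bullet)$ be an isomorphism. Assume one of the following.
\begin{enumerate}
\item[(a)] Each $\Phi_m$ maps $\Fil^i$ to $\Fil^i$ for all $i$.
\item[(b)] Each $\Phi_m$ maps $\Fil^d$ to $\Fil^d$, and $Y$ satisfies \eqref{eq: general}.
\end{enumerate}
In the projective case, $X=tY$ for some $t\in G(C)$. In the abelian case, the conclusions of Theorem \ref{intro: abelian} hold.
\end{thm}

\subsection{Admissible subvarieties}
Let $D=X\setminus X^\circ$. In the projective case, transversality says that $D$ is a normal crossings divisor on $X$, cut out by the coordinate hyperplanes. This also shows that $X_m$ is smooth.

\begin{lemma}\label{lemma: zeros}
Every non-zero $\omega\in\ga^\vee$ vanishes on $T_x$ for only finitely many $x\in X^\circ$. Moreover, the Euler characteristic $e(X^\circ)$ satisfies $(-1)^de(X^\circ)>0$.
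\end{lemma}
\begin{proof}
Let $\Ns$ be the normal bundle of $X$. It is ample: in the projective case it is a quotient of the tangent bundle of $\Pro^g$. Transversality gives an exact sequence
\[ 0\to T_X(-\log D)\to\ga\otimes\Os_X\to\Ns\to0. \]
Let $P$ be the bundle of lines in $\Ns^\vee$. It has dimension $g-1$. The projection from $P$ to the space of lines in $\ga^\vee$ pulls $\Os(1)$ back to an ample bundle, so it is finite. This proves the first claim. Its degree is the top Segre class $c_d(\Omega^1_X(\log D))=(-1)^de(X^\circ)$, which is therefore positive.
\end{proof}

Put $L_X=\varprojlim_mL(X_m)$, and write $H^d(X_m)_\chi$ for the $\chi$-component of $H^d(X_m)_C$.

\begin{lemma}\label{lemma: mellin}
There is a non-zero $f\in\Lambda$ with the following properties.
\begin{enumerate}
\item Restriction identifies $L_X[1/f]$ with $H^d(X^\circ,\Lambda)[1/f]$. This module is free of positive rank.
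\item If $\chi^{p^m}=1$ and $\chi(f)\neq0$, its specialization at $\chi$ is $H^d(X_m)_\chi\cong H^d(X^\circ,\chi)$.
\item Its dual is $H^d(X^\circ,\Lambda^\vee)[1/f]$, through a pairing that specializes at such $\chi$ to a non-zero multiple of the Poincar\'e pairing of $X_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the projective case, let $\tau_i\in\Gamma$ generate the subgroup that scales the $i$th coordinate. It fixes pointwise the divisor $x_i=0$ of $X_m$. Filtering by unions of these divisors, we see that $f_0=\prod_{i=0}^g(\tau_i-1)$ kills the cohomology of $X_m\setminus X_m^\circ$. In the abelian case, put $f_0=1$. By excision and duality, the maps
\[ H^i_c(X_m^\circ,\Z_p)\to H^i(X_m,\Z_p)\to H^i(X_m^\circ,\Z_p) \]
have kernels and cokernels killed by $f_0$. The same holds for their inverse limits.

Take for $f$ a multiple of $f_0$ that satisfies Lemma \ref{lemma: generic} for $\Lambda$ and $\Lambda^\vee$ on $X^\circ$. The map $\varprojlim_mH^d(X_m,\Z_p)\to L_X$ is surjective by compactness. An element of its kernel specializes to zero at every character, so it vanishes in the free module $H^d(X^\circ,\Lambda)[1/f]$. This gives the identification in (1), as well as (2). Poincar\'e duality on $X^\circ$ gives (3).

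By Proposition \ref{prop: full rank}, the cohomology of $\Lambda$ and of $\Lambda^\vee$ vanishes in degrees below $d$. By duality, it is torsion in degrees above $d$. So the rank in (1) is $(-1)^de(X^\circ)$, which is positive.
\end{proof}

\begin{lemma}\label{lemma: general}
Let $Y\subseteq\Pro^g$ be smooth of dimension $d$, with $g\geq6d$. Then \eqref{eq: general} holds for a general choice of homogeneous coordinates $\ell_0,\dots,\ell_g$.
\end{lemma}
\begin{proof}
Represent a point of $Y^\circ$ by a vector $y$, and a non-zero tangent vector by a vector $v\notin Cy$ of the affine tangent space. The corresponding element of $\ga=C^{g+1}/C(1,\dots,1)$ is $(\ell_i(v)/\ell_i(y))_i$. If \eqref{eq: general} fails, there are $k\leq3$ distinct points $y_s$ and non-zero tangent vectors $v_s$ whose images sum to zero in $\ga$. After adding a multiple of $y_1$ to $v_1$, all the $\ell_i$ are zeros of the polynomial
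\[ Q(\ell)=\sum_s\ell(v_s)\prod_{s'\neq s}\ell(y_{s'}). \]
This polynomial is non-zero, since it is not divisible by $\ell(y_1)$.

Up to scalars, $Q$ depends on at most $2kd\leq6d$ parameters: there are $kd$ for the points, $kd$ for the tangent vectors and one for the added multiple, less one for scaling. Lying on a given hypersurface $Q=0$ is one condition on each $\ell_i$. So $g+1>6d$ general linear forms lie on none of them simultaneously.
\end{proof}

\subsection{The difference tower}
Let $W=X^\circ\times Y^\circ$, of dimension $n=2d$. We give it the tower defined by $W\to G\times G'$ and the difference map $\Gamma\oplus\Gamma\to\Gamma$. So $W_m$ is the quotient of $X_m^\circ\times Y_m^\circ$ by the diagonal action, and the associated local system is $\Lambda\boxtimes_\Lambda\Lambda^\vee$. At a point $(x,y)$, the common kernel of the forms of this tower is
\begin{equation}\label{eq: kernel}
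\{(u,u)\mid u\in T_x\cap T_y\}.
\end{equation}

\begin{proposition}\label{prop: semismall}
The tower on $W$ is semismall. If $Y$ satisfies \eqref{eq: general}, then every relevant subvariety has codimension $0$ or $d$.
\end{proposition}
\begin{proof}
Let $S\subseteq W$ be smooth and irreducible of codimension $j$. Shrink it so that $k=\dim(T_x\cap T_y)$ is constant on $S$. By \eqref{eq: kernel}, we have
\[ \rk(S)\geq\dim S-k=n-j-k. \]
So semismallness follows if $k\leq j$. To prove this, we may assume that $k\geq1$.

The forms $\omega\in\ga^\vee$ that kill $T_x+T_y$ make up a space of dimension $g-2d+k\geq1$. Hence the triples $(x,y,[\omega])$ with $(x,y)\in S$ and $\omega\neq0$ in this space form a variety of dimension
\[ (2d-j)+(g-2d+k-1)=g-1+k-j. \]
The pairs $(x,[\omega])$ with $\omega(T_x)=0$ form a variety of dimension $g-1$. The map that forgets $y$ has finite fibres, by Lemma \ref{lemma: zeros} for $Y$. Thus $k\leq j$.

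Now assume \eqref{eq: general}, and let $S$ be relevant with $j\geq1$. The above inequalities force $k=j$. So the triples $(x,y,u)$ with $(x,y)\in S$ and $0\neq u\in T_x\cap T_y$ form a variety of dimension $2d$. By \eqref{eq: general}, it maps injectively to the tangent bundle of $X^\circ$, hence dominantly. In particular, $S$ dominates $X^\circ$. For general $x$, there is thus a dense open set $E\subseteq T_x\setminus\{0\}$ each of whose vectors lies in some $T_y$.

Fix $u\in E$, say $u\in T_y$. For general $u'\in T_x$, both $u'$ and $u+u'$ lie in $E$, say in $T_{y'}$ and $T_{y''}$. Condition \eqref{eq: general} forces $y=y'=y''$. Therefore $T_x=T_y$, and no other tangent space of $Y^\circ$ meets $T_x$ non-trivially. So $S\to X^\circ$ is generically injective, and $j=d$.
\end{proof}

\begin{proposition}\label{prop: class}
Let $c=d$ in case (a) of Theorem \ref{thm: torelli}, and $c=1$ in case (b). There is a non-torsion class $\gamma\in H^{2d}(W,\Lambda)$ with $\gamma_m\in F^c(W_m)$ for all $m$.
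\end{proposition}
\begin{proof}
Let $f$ satisfy Lemma \ref{lemma: mellin} for both $X$ and $Y$. By that lemma, the isomorphism $L_Y[1/f]\to L_X[1/f]$ given by $\Phi$ is a non-zero element of the free module
\[ \big(H^d(X^\circ,\Lambda)\otimes_\Lambda H^d(Y^\circ,\Lambda^\vee)\big)[1/f]. \]
Write it as $\delta/f^a$, with $\delta$ in the tensor product before localization. Let $\gamma$ be the image of $f\delta$ under the external product. It is non-torsion by the K\"unneth formula over the fraction field of $\Lambda$.

Fix $m$, and let $\chi^{p^m}=1$. If $\chi(f)=0$, the $\chi$-component of $\gamma_m$ vanishes. Otherwise, let
\[ \phi_\chi\in H^d(X_m)_C\otimes H^d(Y_m)_C \]
correspond under Poincar\'e duality to the composite of $\Phi_m$ with the projector onto the $\chi$-component. By Lemma \ref{lemma: mellin}, the pullback to $X_m^\circ\times Y_m^\circ$ of the $\chi$-component of $\gamma_m$ is a multiple of the restriction of $\phi_\chi$.

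The projector respects the Hodge--Tate filtration. Lemma \ref{lemma: strictness}(1) then shows that $\phi_\chi$ lies in $\sum_i\Fil^i\otimes\Fil^{d-i}$ in case (a), and in $\Fil^1\otimes\Fil^0+\Fil^0\otimes\Fil^1$ in case (b). In both cases, $\phi_\chi\in\Fil^cH^{2d}(X_m\times Y_m)_C$. So the pullback of $\gamma_m$ lies in $F^c(X_m^\circ\times Y_m^\circ)$. Taking its trace to $W_m$ and dividing by the degree, we get $\gamma_m\in F^c(W_m)$.
\end{proof}

\subsection{The correspondence}

\begin{proof}[Proof of Theorem \ref{thm: torelli}]
Let $\gamma$ be the class of Proposition \ref{prop: class}. Its product with some non-zero element of $\Lambda$ is supported in codimension $d$. In case (a), this follows from Proposition \ref{prop: semismall} and Theorem \ref{thm: cycles}. In case (b), we apply Proposition \ref{prop: step}(2) for $j=0$, and then Proposition \ref{prop: step}(1) for $0<j<d$, as Proposition \ref{prop: semismall} allows.

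Since $\gamma$ is non-torsion, Lemma \ref{lemma: middle} yields a closed irreducible $\Sigma\subseteq W$ of dimension $d$ on whose smooth locus the tower is trivial. The forms of the tower vanish there. By \eqref{eq: kernel}, both projections are injective on the tangent spaces of $\Sigma^{\mathrm{sm}}$. So $\Sigma$ dominates both $X$ and $Y$.

Consider the projective case. Triviality of the tower implies that each coordinate of the map $\Sigma\to\G_m^g$, $(x,y)\mapsto xy^{-1}$, is a $p^m$th power in the function field of $\Sigma$ for every $m$. Such a function has trivial divisor on a smooth projective model, so it is constant. Hence $x=ty$ on $\Sigma$ for some $t\in G(C)$, and $X=tY$.

Consider the abelian case. The tower is also trivial on a resolution $\widetilde\Sigma$ of $\Sigma$. Let $P$ be the Albanese variety of $\widetilde\Sigma$, and let $q\colon P\to A$ and $h\colon P\to B$ be induced by the projections. Triviality means that
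\[ T_ph=T_p\alpha\circ T_pq. \]
By Lemma \ref{lemma: zeros}, $X$ lies in no translate of a proper abelian subvariety, so $q$ is surjective. The displayed equality shows that $h$ kills the identity component of $\ker q$. Hence $Nh=\psi\circ q$ for an integer $N\geq1$ and a homomorphism $\psi\colon A\to B$, and $T_p\psi=N\,T_p\alpha$. In particular, $\psi$ is an isogeny inducing $N\alpha$. If $p$ divides $N$, then $\psi$ kills $A[p]$, and we can divide both $N$ and $\psi$ by $p$. So we may take $N$ prime to $p$. The map $(x,y)\mapsto\psi(x)-Ny$ is constant on $\Sigma$, so $\psi(X)$ is a translate of $[N](Y)$.

Suppose finally that $X$ and $Y$ have trivial stabilizers. The union of the sets $Y\cap(Y+t)$, for $0\neq t\in B[N]$, is a proper closed subset of $Y$. For $y$ outside it, $Ny$ determines $y$. So $\Sigma\to X$ is generically injective, hence birational. The same argument with $\ker\psi$ shows that $\Sigma\to Y$ is birational. Rational maps from smooth varieties to abelian varieties are morphisms. So the resulting birational map from $X$ to $Y$ and its inverse are both morphisms, and $X\cong Y$.
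\end{proof}

\begin{proof}[Proof of Theorems \ref{intro: projective} and \ref{intro: abelian}]
Theorem \ref{intro: abelian}, and the implication (2)$\Rightarrow$(1) of Theorem \ref{intro: projective}, are case (a) of Theorem \ref{thm: torelli}. By Fargues' classification, $\Phi_m$ comes from an isomorphism $\Hs^d(Y_m)\cong\Hs^d(X_m)$ exactly when it identifies the subspaces $\Fil^d$. So (3)$\Rightarrow$(1) is case (b), together with Lemma \ref{lemma: general}. Conversely, if $X=tY$, a compatible system of $p$-power roots of $t$ gives compatible $\Gamma$-equivariant isomorphisms $Y_m\cong X_m$. These yield (2) and (3).
\end{proof}

\end{document}
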